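\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\B{\mathcal{B}}
\def\CC{\mathscr{C}}
\def\KK{\mathscr{K}}
\def\RR{\mathscr{R}}
\def\ph{\varphi}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Stable quasicrystals]{KAM theory and nonlinear stability for
quasicrystals in the Lifshitz--Petrich model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lifshitz--Petrich equation, a standard continuum model of
planar quasicrystals.

We prove that it has analytic steady states with exact twelvefold or tenfold
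symmetry, and that they are asymptotically stable under small localized
perturbations. Near onset this holds for every value of the parameters in an
explicit range, with no resonant values removed. The range is sharp.

Existence follows from a KAM theorem in \emph{a-posteriori} form, which applies
to a class of gradient equations in two and three dimensions. The linearized
equation is factored by means of the derivatives of the hull function. The same
factorization gives the stability.
\end{abstract}

\maketitle

\section{Introduction}

The model of Lifshitz and Petrich \cite{LP} describes a real field $u$ on the
plane by the equation
\[
\partial_t u=\varepsilon u-c(\Delta+1)^2(\Delta+q^2)^2u+gu^2-u^3,
\qquad c>0,\quad g\neq0 .
\]
Put $\lambda=\varepsilon/g^2$ and $\mu=|g|/\sqrt c$. After rescaling $u$ by $g$
and time by $c$, the equation becomes
\begin{equation}\label{flow}
\partial_t u=-P^2u-\mu^2W'(u),\qquad
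W(u)=-\tfrac\lambda2u^2-\tfrac13u^3+\tfrac14u^4,
\end{equation}
with $P=(\Delta+1)(\Delta+q^2)$. This is the gradient flow of the formal energy
$\int\frac12(Pu)^2+\mu^2W(u)$. Small $\mu$ corresponds to onset, or to the
limit $c\to\infty$ studied in \cite{LP}.

The question we address is whether \eqref{flow} has \emph{stable
quasicrystals}. By a quasicrystal we mean a quasi-periodic steady state with a
rotational symmetry that no periodic pattern can have. We prove that it does,
for $q=2\cos(\pi/12)$ and for $q=2\cos(\pi/5)$. See Theorem~\ref{thm:LP}.

The model was introduced to explain the twelvefold patterns observed in Faraday
waves \cite{EF}, and it was later applied to soft matter \cite{BDL}. The
evidence for its quasicrystalline phases comes from simulations and from
comparing the energies of trial patterns \cite{LP,JTZS,SBL}. It is not clear
that such patterns are near true solutions. Their wave vectors generate a dense
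subgroup of the plane, which accumulates on the circles where the symbol of $P$
vanishes. So there are small divisors \cite{RR}.

The rigorous work has mostly concerned the Swift--Hohenberg equation. Iooss and
Rucklidge \cite{IR10} found approximate solutions with exponentially small
error. Braaksma, Iooss and Stolovitch \cite{BIS} obtained exact solutions in
Sobolev spaces by a Nash--Moser scheme. That method was extended to convection
\cite{BI} and to superposed hexagons \cite{IR22}. These constructions discard
parameter values in order to avoid resonances, and they do not prove stability.
Time-dependent quasicrystalline solutions are constructed in \cite{MRRZ}.

Nonlinear stability is known for periodic patterns such as rolls
\cite{Sch,Uec}, where Bloch waves are available. For quasicrystals, stability
has been studied through amplitude equations \cite{ER} and phenomenological
elasticity \cite{Lev}. We know of no earlier proof of stability, even linear,
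for a steady quasicrystal of a pattern-forming equation. Nor do we know of an
existence proof valid on an open set of parameters.

\subsection{Hull functions}

It costs nothing to be more general. Let $d\in\{2,3\}$. Let $P=P(-i\nabla)$,
where $P(p)$ is a real, even, elliptic polynomial on $\R^d$ of degree $D\ge2$.
Its zero set $\CC$ is compact.

Let $\Lambda\subset\R^d$ be the group generated by rationally independent
vectors $k_1,\dots,k_N$. For $k=\sum n_jk_j$ write $n(k)=(n_1,\dots,n_N)$. On
$\T^N=(\R/2\pi\Z)^N$ put $e_k(\theta)=e^{in(k)\cdot\theta}$. We look for steady
states
\[
u_\theta(x)=U(\theta+\Omega x),\qquad
\Omega x=(k_1\cdot x,\dots,k_N\cdot x),\qquad
U=\sum_{k\in\Lambda}\hat U(k)e_k .
\]
On the torus, $\partial_\alpha$ denotes $\partial/\partial\theta_\alpha$, and
$\nabla$ denotes differentiation along the image of $\Omega$. Thus
$\nabla e_k=ike_k$ and $Pe_k=P(k)e_k$. The \emph{hull function} $U$ has to
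satisfy
\begin{equation}\label{hull}
\E(U):=P^2U+\mu^2W'(U)=0 .
\end{equation}

\subsection{Approximate null vectors and an extra unknown}

Our method comes from the work of Su and de la Llave \cite{SL} on
Frenkel--Kontorova chains in quasi-periodic media. They differentiate the hull
equation along its symmetry and obtain an approximate null vector of the
linearization. With it they factor Newton's equation, up to a quadratic error.
They also add an unknown, which a variational identity later shows to be zero.
No dynamical system is needed. The factorization goes back to
\cite{Koz,Mos88,LM}, and the extra unknown to \cite{Mos67}. For chains replaced
by lattices $\Z^d$, see \cite{HY}.

Equation \eqref{hull} has $N$ approximate null vectors $\partial_\alpha U$, the
phonons and phasons of \cite{Lev}. Three new difficulties appear.

First, we cannot divide by these functions. We write a correction redundantly
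as $\partial U\cdot\ph+w$, and we let an extra unknown remove the redundancy.

Second, the factorization leaves a first order term in $\ph$. We show that its
coefficient is almost divergence free, and absorb it with a skew potential, as
is done in homogenization \cite{JKO}.

Third, all wave vectors near $\CC$ are soft, not just those of the pattern. We
control the others by an arithmetic count of resonances.

After these steps the linearized operator is a coercive form in
$(\nabla\ph,w)$. The only small divisors left occur in recovering $\ph$ from
$\nabla\ph$ and in finding the skew potential. They do not depend on the
parameters, which is why no parameter has to be discarded.

\section{Function spaces and preliminary estimates}

\subsection{Spaces}

Let $|n|=\sum|n_j|$. For functions on $\T^N$ and $\sigma,s\ge0$ put
\[
\|f\|_{\sigma,s}=\sum_k|\hat f(k)|(1+|n(k)|)^se^{\sigma|n(k)|},\qquad
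|f|_\sigma^2=\sum_k|\hat f(k)|^2e^{2\sigma|n(k)|},
\]
and $\|f\|_\sigma=\|f\|_{\sigma,0}$. Each $\|\cdot\|_{\sigma,s}$ is an algebra
norm. A derivative $\nabla$ or $\partial$ costs one unit of $s$. For
$0<\delta<\sigma\le1$,
\begin{equation}\label{cauchy}
|f|_\sigma\le\|f\|_\sigma,\qquad |fh|_\sigma\le\|f\|_\sigma|h|_\sigma,\qquad
\|f\|_{\sigma-\delta,s}\le C_s\delta^{-s-N/2}|f|_\sigma .
\end{equation}

Let $T_\sigma$ be the Fourier multiplier $e^{\sigma|n(k)|}$. Regard $f$ and
$f_0$ as multiplication operators on $L^2(\T^N)$. Comparing matrix entries
gives
\begin{equation}\label{conj}
\|T_\sigma fT_\sigma^{-1}-f_0\|_{L^2\to L^2}\le\|f-f_0\|_\sigma
+\sum_k|\hat f_0(k)|\big(e^{\sigma|n(k)|}-1\big).
\end{equation}

Several arguments take place in \emph{two settings}. In the first, functions
live on $\T^N$ and frequencies range over $\Lambda$, with counting measure. In
the second, functions live on $\R^d$, frequencies range over $\R^d$, and every
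coefficient defined on $\T^N$ is evaluated at $\theta+\Omega x$. In both,
$\ip{\cdot,\cdot}$ and $\|\cdot\|$ are the $L^2$ product and norm, and $\Pi$ is
the projection on the frequencies $|p|\le\mu$. We always assume $\mu\le1$.

We use pairs $X=(\ph,w)$, where $w$ is scalar, $\ph$ has $N$ components and
$\Pi\ph=\ph$. Their norm is
\[
\tn{X}^2=\|\nabla\ph\|^2+\|Pw\|^2+\mu^2\|w\|^2 .
\]
Note that $\|\nabla^\gamma\ph\|\le\|\nabla\ph\|$ for every multi-index
$\gamma\ne0$. On the torus we let $\mathscr H$ be the Hilbert space obtained by
completing the pairs for which $\ph$ has mean zero.

Until Section~\ref{sec:stab}, the constants $c,C>0$ are independent of $\mu$,
$\sigma$, $\delta$ and $\theta$.

\subsection{Diophantine properties}

We assume throughout:
\begin{itemize}
\item[(H1)] There are $c,\tau>0$ such that $|k|\ge c|n(k)|^{-\tau}$ for all
$k\in\Lambda\setminus\{0\}$.
\end{itemize}
This is a condition on $\Lambda$ alone.

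\subsection{Cohomology equations}

If $h$ has mean zero on $\T^N$, then $\Delta f=h$ has a unique solution of mean
zero. By (H1),
\begin{equation}\label{cohom}
\|\nabla f\|_{\sigma,s}\le C\|h\|_{\sigma,s+\tau}.
\end{equation}
Let $b=(b^1,\dots,b^d)$ have mean zero. Solve $\Delta\chi=\nabla\cdot b$ and
$\Delta\Psi^{ij}=\nabla_jb^i-\nabla_ib^j$. Then, summing over repeated indices,
\begin{equation}\label{hodge}
b^i=\nabla_i\chi+\nabla_j\Psi^{ij},\qquad \Psi^{ij}=-\Psi^{ji},\qquad
\|\Psi\|_\sigma\le C\|b\|_{\sigma,\tau}.
\end{equation}

\section{Statement of the main results}

\subsection{Statement for the Lifshitz--Petrich model}

Identify $\R^2$ with $\mathbb C$. For $Q\in\{12,10\}$ let
$\zeta=e^{2\pi i/Q}$ and $\Lambda=\Z[\zeta]$, with basis
$1,\zeta,\zeta^2,\zeta^3$. Define $\omega$, $q=|\omega|$, an interval $I_Q$ and
an amplitude $a(\lambda)$ by the table
\[
\renewcommand{\arraystretch}{1.6}
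\begin{array}{c|c|c|c|c}
Q&\omega&q&I_Q&a(\lambda)\\ \hline
12&1+\zeta&2\cos\frac\pi{12}&\big(-\frac{16}{141},\frac{208}{867}\big)&
\frac{4+\sqrt{16+141\lambda}}{141}\\
10&\zeta+\zeta^{-1}&2\cos\frac\pi5&\big(-\frac3{31},\frac{16}{243}\big)&
\frac{3+\sqrt{9+93\lambda}}{93}
\end{array}
\]
Let $S=\{\zeta^j,\ \omega\zeta^j:\ 0\le j<Q\}$.

\begin{theorem}\label{thm:LP}
Let $P=(\Delta+1)(\Delta+q^2)$ and let $J\subset I_Q$ be compact. There are
$\mu_0,\sigma,C>0$ with the following property. For every $\lambda\in J$ and
every $\mu\in(0,\mu_0]$, equation \eqref{hull} has a real analytic solution $U$
with
\[
\Big\|U-a(\lambda)\sum_{k\in S}e_k\Big\|_\sigma\le C\mu^2 .
\]
The steady state $u_0$ is invariant under the rotation by $2\pi/Q$ and has no
nonzero period. Every $u_\theta$ is stable in the sense of
Theorem~\ref{thm:stab} below.
\end{theorem}

Neither end of $I_Q$ can be moved. See Section~\ref{sec:sharp}.

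\subsection{Statement of the a-posteriori result}

We return to general $P$ and $\Lambda$. Besides (H1), we assume:
\begin{itemize}
\item[(H2)] \emph{Amplitude equation.} The set $S=\Lambda\cap\CC$ is finite.
We are given $U_0=\sum_{k\in S}a_ke_k$, with $a_k=a_{-k}$ real, such that the
Fourier coefficients of $W'(U_0)$ vanish on $S$.

\item[(H3)] \emph{Modes of the pattern.} Let $V=W''(U_0)$. The matrix
$H=(\hat V(k-k'))_{k,k'\in S}$ is nonnegative. Its kernel consists of the
vectors $(a_k\,n(k)\cdot\xi)_{k\in S}$ with $\xi\in\mathbb C^N$. Moreover,
\[
\sum_{k\in S}a_k^2\,(\nabla P(k)\cdot p)^2\,|n(k)\cdot\xi|^2>0
\qquad\text{for }p\neq0,\ \xi\ne0 .
\]

\item[(H4)] \emph{The other critical modes.} For every $p\in\CC\setminus S$,
\[
\sum_{\kappa\in\Lambda\setminus\{0\},\ p+\kappa\in\CC}|\hat V(\kappa)|<\hat V(0).
\]
\end{itemize}
None of these conditions involves $\mu$. A \emph{symmetry} is an orthogonal map
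$R$ with $R\Lambda=\Lambda$, $P\circ R=P$ and $a_{Rk}=a_k$. We call $U$
invariant under $R$ if $\hat U(Rk)=\hat U(k)$. The map $-1$ is always a
symmetry.

\begin{theorem}\label{thm:KAM}
Assume {\rm(H1)--(H4)}. There are $s,A,\rho,\sigma_0,\mu_0,C>0$ such that the
following holds for $0<\mu\le\mu_0$ and $0<\sigma\le\sigma_0$. Let $U$ be real,
with
\[
\|U-U_0\|_{\sigma,s}\le\tfrac12\rho\mu,\qquad
\|\E(U)\|_\sigma\le C^{-1}\sigma^A\mu^3 .
\]
Then there is a real $U^*$ with $\E(U^*)=0$,
$\|U^*-U_0\|_{\sigma/2,s}\le\rho\mu$ and
\[
\|U^*-U\|_{\sigma/2,s}\le C\sigma^{-A}\mu^{-2}\|\E(U)\|_\sigma .
\]
It is invariant under every symmetry under which $U$ is invariant.

In particular, for all small $\mu$ there is a solution with
$\|U^*-U_0\|_{\sigma_0/2,s}\le C\mu^2$ that is invariant under all symmetries.
\end{theorem}

The constants are uniform when $(\lambda,(a_k))$ ranges over a compact set on
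which the hypotheses hold.

\subsection{Statement of the stability result}

Given a steady state $u_\theta$, let $L_\theta=P^2+\mu^2W''(u_\theta)$ and
\[
\F(v)=\tfrac12\ip{v,L_\theta v}
+\mu^2\int_{\R^d}\Big(\tfrac13(3u_\theta-1)v^3+\tfrac14v^4\Big)dx .
\]
For $v$ of compact support, $\F(v)$ is the change of energy from $u_\theta$ to
$u_\theta+v$.

\begin{theorem}\label{thm:stab}
In the setting of Theorem~\ref{thm:KAM}, let $U$ be a real even solution of
\eqref{hull} with $\|U-U_0\|_{\sigma,s}\le\rho\mu$. There are $\delta_*,C>0$,
depending on $\mu$ but not on $\theta$, such that:
\begin{itemize}
\item[(a)] $L_\theta\ge0$ on $L^2(\R^d)$.
\item[(b)] $\F(v)>0$ for every $v\in H^D(\R^d)$ with $0<\|v\|\le\delta_*$.
\item[(c)] Let $v_0\in H^D(\R^d)$ and $\|v_0\|\le\delta_*$. Then the solution
$u_\theta+v(t)$ of \eqref{flow} with $v(0)=v_0$ exists for all $t\ge0$. The
norm $\|v(t)\|$ is nonincreasing, and for $t\ge1$
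\[
\F(v(t))\le\frac Ct\|v_0\|^2,\qquad
\|v(t)\|_{L^\infty}\le C\Big(\frac{\log(2+t)}t\Big)^{1/2}\|v_0\| .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Only the $L^2$ norm of the perturbation has to be small. Up to the logarithm,
the rate in (c) is that of the planar heat equation with $L^2$ data.
\end{remark}

\section{Proof of Theorem~\ref{thm:KAM}}

Section~\ref{sec:motiv} derives the identity on which the iteration rests.
Section~\ref{sec:step} describes one step, Section~\ref{sec:est} estimates it,
and Section~\ref{sec:conv} proves convergence. We fix $s=2D+\tau+2$, which
covers all the derivatives used below.

\subsection{Motivation for the iterative step}\label{sec:motiv}

Let $U$ be an approximate solution, and write
\[
E=\E(U),\qquad L=P^2+\mu^2W''(U),\qquad l=\partial U,\qquad m=Pl .
\]
The functions $l$ and $m$ have $N$ components. Since $PU_0=0$, we have
$m=P\partial(U-U_0)$.

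Newton's equation is $Lv=-E$. Differentiating the definition of $E$ gives
$Ll=\partial E$. Hence, for $v=l\cdot\ph+w$,
\begin{equation}\label{Lv}
Lv=Lw+[P^2,\ph]l+\ph\cdot\partial E .
\end{equation}
Here $[P,\ph]f=P(\ph\cdot f)-\ph\cdot Pf$, and likewise for $P^2$. By Leibniz'
rule,
\[
[P,\ph]f=\sum_{\gamma\neq0}\nabla^\gamma\ph\cdot P_\gamma f,
\]
where $P_\gamma$ has symbol $(-i)^{|\gamma|}\partial_p^\gamma P/\gamma!$. The
last term of \eqref{Lv} is quadratically small. The other terms contain $\ph$
only through its derivatives.

Many pairs $(\ph,w)$ give the same $v$. To select one, put
\[
l_0=\partial U_0,\qquad G=\sum_{k\in S}a_k^2\,n(k)\otimes n(k),\qquad
z=G^{-1}\Pi(l_0w).
\]
The matrix $G$ is positive definite by (H3). We will add the term
$\mu^2l_0\cdot z$ to the equation, and show afterwards that it is negligible.

\begin{lemma}\label{lem:identity}
Let $\|U-U_0\|_{\sigma,s}\le1$. There are matrix functions $M_{j\gamma}$, for
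$1\le|\gamma|<D$, with $\|M_{j\gamma}\|_\sigma\le C\|U-U_0\|_{\sigma,s}$, such
that the following holds in both settings. For pairs $X=(\ph,w)$ and
$X'=(\psi,w')$,
\begin{equation}\label{identity}
\ip{l\cdot\psi+w',\,Lw+[P^2,\ph]l}+\mu^2\ip{w',l_0\cdot z}
=\B_U(X',X)+\ip{\psi,\RR}.
\end{equation}
Here
\begin{align*}
\B_U(X',X)={}&\ip{Pw'+[P,\psi]l,\ Pw+[P,\ph]l}
+\mu^2\ip{w',\,W''(U)w+l_0\cdot z}\\
&+\ip{w',[P,\ph]m}+\ip{[P,\psi]m,w}
+\sum_{j,\gamma}\ip{\nabla_j\psi,M_{j\gamma}\nabla^\gamma\ph},
\end{align*}
and
\[
\RR_\alpha=w\,\partial_\alpha E+\nabla\chi_{\alpha\beta}\cdot\nabla\ph^\beta,
\qquad
\Delta\chi_{\alpha\beta}=l_\alpha\partial_\beta E-l_\beta\partial_\alpha E .
\]
\end{lemma}

\begin{proof}
We have $[P^2,\ph]l=P([P,\ph]l)+[P,\ph]m$. Also, by \eqref{Lv},
\[
\ip{l\cdot\psi,Lw}=\ip{[P^2,\psi]l+\psi\cdot\partial E,\,w}.
\]
These two formulas account for all the terms that contain $w$ or $w'$. What
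remains is
\begin{equation}\label{phph}
\ip{l\cdot\psi,[P^2,\ph]l}=\ip{[P,\psi]l,[P,\ph]l}
+\sum_{\gamma\ne0}\ip{\psi^\alpha,c^\gamma_{\alpha\beta}\nabla^\gamma\ph^\beta},
\end{equation}
where $c^\gamma_{\alpha\beta}=m_\alpha P_\gamma l_\beta+l_\alpha P_\gamma m_\beta$.
Every coefficient $c^\gamma$ contains a factor $m$.

In the terms with $|\gamma|\ge2$, integrate by parts repeatedly. Stop when
either a derivative has fallen on $\psi$ or only one derivative is left on
$\ph$. The sum in \eqref{phph} becomes a sum of terms of the type
$\ip{\nabla_j\psi,M\nabla^\gamma\ph}$, plus
\[
\ip{\psi^\alpha,\,b_{\alpha\beta}\cdot\nabla\ph^\beta}.
\]
The component $b^i$ equals $c^\gamma$ with $\nabla^\gamma=\nabla_i$, plus
derivatives of the other $c^\gamma$. So
$\|b\|_{\sigma,\tau}\le C\|U-U_0\|_{\sigma,s}$.

For $|\gamma|=1$, the mean of $c^\gamma_{\alpha\beta}$ is
\[
2\sum_kn_\alpha(k)n_\beta(k)\,\hat U(k)\hat U(-k)\,P(k)P_\gamma(k).
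\]
The summand is odd in $k$. Therefore $b$ has mean zero.

So far we have not used $\Pi\ph=\ph$. On the torus, take $\psi$ constant and
$\ph$ arbitrary in \eqref{phph}. We get
\[
\nabla\cdot b_{\alpha\beta}=l_\alpha P^2l_\beta-l_\beta P^2l_\alpha
=l_\alpha Ll_\beta-l_\beta Ll_\alpha
=l_\alpha\partial_\beta E-l_\beta\partial_\alpha E .
\]
Now apply \eqref{hodge} to each $b_{\alpha\beta}$. The gradient part gives the
second term of $\RR$. Since $\Psi$ is skew, the other part gives
\[
\ip{\psi^\alpha,\nabla_j\Psi^{ij}_{\alpha\beta}\nabla_i\ph^\beta}
=-\ip{\nabla_j\psi^\alpha,\Psi^{ij}_{\alpha\beta}\nabla_i\ph^\beta},
\]
which we include among the terms with $M_{j\gamma}$.
\end{proof}

\subsection{Formulation of the iterative step}\label{sec:step}

\begin{algorithm}\label{alg}
Given $U$:
\begin{itemize}
\item[1)] Compute $E$, $l$ and the form $\B_U$.
\item[2)] Find $X=(\ph,w)\in\mathscr H$ such that
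\begin{equation}\label{system}
\B_U(X',X)=-\ip{l\cdot\psi+w',E}\qquad\text{for all }X'=(\psi,w')\in\mathscr H .
\end{equation}
\item[3)] Recover $\ph$ from $\nabla\ph$, and replace $U$ by $U+v$, where
$v=l\cdot\ph+w$.
\end{itemize}
\end{algorithm}

\begin{remark}\label{rem:sym}
By \eqref{identity}, the form $\B_U$ does not depend on the order of the
integrations by parts. A symmetry acts through an automorphism of $\T^N$. Under
it $l$ and $l_0$ transform as covectors, while $\ph$ and $z$ transform as
vectors. So \eqref{system} is covariant. Once its solution is known to be
unique, $v$ is real and invariant whenever $U$ is.
\end{remark}

\subsection{Estimates on the quasi-Newton step}\label{sec:est}

\subsubsection{Coercivity at leading order}

For $U=U_0$ we have $m=0$. Writing $v=l_0\cdot\ph+w$, we get
\[
\B_{U_0}(X,X)=\|Pv\|^2+\mu^2\ip{w,Vw}+\mu^2\ip{z,Gz}.
\]

\begin{lemma}\label{lem:coercive}
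For small $\mu$, in both settings, $\B_{U_0}(X,X)\ge c\tn X^2$.
\end{lemma}

\begin{proof}
The frequencies of $V$ lie in the finite set $\Sigma=S\cup(S+S)$. Choose
$\eta>0$ so small that:
\begin{itemize}
\item[(i)] Distinct points of $S$ are more than $2\eta$ apart.
\item[(ii)] If $k\in S$ and $\kappa\in\Sigma$, then either $k+\kappa\in S$ or
$\operatorname{dist}(k+\kappa,\CC)>2\eta$.
\item[(iii)] For $|p|\le\eta$,
$\sum_{k\in S}P(k+p)^2a_k^2|n(k)\cdot\xi|^2\ge c|p|^2|\xi|^2$.
\end{itemize}
Condition (ii) can be met because $\Lambda\cap\CC=S$. Condition (iii) follows
from (H3) and Taylor's formula. Assume $\mu<\eta$.

Let $Z_1$ be the open $\eta$-neighborhood of $S$. For $\eta'\le\eta$, let $Z_2$
be the open $\eta'$-neighborhood of $\CC$ with $Z_1$ removed. Let $Z_3$ consist
of the remaining frequencies. Split $w=w_1+w_2+w_3$ accordingly.

\emph{The region $Z_2$.} We claim that, for $\eta'$ small and every $p\in Z_2$,
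\begin{equation}\label{schur}
\sum_{\kappa\ne0,\ p+\kappa\in Z_2}|\hat V(\kappa)|\le\hat V(0)-c .
\end{equation}
Only finitely many subsets of $\Sigma$ occur in (H4), so (H4) holds with a
uniform margin $c$. Suppose \eqref{schur} fails at points $p_j$, with
$\eta'_j\to0$. Passing to a subsequence, the same vectors $\kappa\in\Sigma$
occur for all $j$, and $p_j\to p\in\CC\setminus S$. Each of these $\kappa$
satisfies $p+\kappa\in\CC$, which contradicts (H4).

Fix such an $\eta'$. Schur's test gives $\ip{w_2,Vw_2}\ge c\|w_2\|^2$.

\emph{The region $Z_1$.} For $k\in S$ and $|p|<\eta$, let $y_k(p)$ be the
Fourier transform of $\bar e_kw$ at $p$. Write
\[
y_k(p)=ia_k\,n(k)\cdot\xi(p)+y_k^\perp(p),\qquad y^\perp(p)\perp\ker H .
\]
By (i), (ii) and (H3),
\[
\ip{w_1,Vw_2}=0,\qquad
\ip{w_1,Vw_1}=\int\bar y\cdot Hy\ge c\int|y^\perp|^2 .
\]
The Fourier transform of $l_0w$ at $p$ is $-i\sum_ka_kn(k)y_k(p)=G\xi(p)$.
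Hence $\hat z(p)=\xi(p)$ for $|p|\le\mu$. The components of $v$ that correspond
to $y_k$ are
\[
v_k(p)=ia_k\,n(k)\cdot(\xi+\hat\ph)(p)+y_k^\perp(p).
\]

\emph{The region $Z_3$.} Here $|P|\ge c$, and $v$ and $w$ have the same
component. So $\|w_3\|\le C\|Pv\|$. The terms of $\mu^2\ip{w,Vw}$ that contain
$w_3$ are therefore bounded by $\frac12\|Pv\|^2+C\mu^4\|w\|^2$.

Altogether,
\begin{equation}\label{almost}
\B_{U_0}(X,X)\ge c\,\mathscr N-C\mu^4\|w\|^2,
\end{equation}
where
\[
\mathscr N=\|Pv\|^2+\mu^2\Big(\int|y^\perp|^2+\|w_2\|^2+\|z\|^2\Big).
\]
It remains to show that $\tn X^2\le C\mathscr N$. By (iii) and the bound
$|P(k+p)|\le C|p|$,
\[
|p|^2|\xi+\hat\ph|^2\le C\sum_{k\in S}P(k+p)^2|v_k|^2+C|p|^2|y^\perp|^2 .
\]
For $|p|\le\mu$ we have $\xi=\hat z$. Integrating over this ball gives
$\|\nabla\ph\|^2\le C\mathscr N$.

For $\mu<|p|<\eta$ we have $\hat\ph=0$. Multiply the inequality by
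$\mu^2/|p|^2\le1$ and integrate. This bounds the integral of $\mu^2|\xi|^2$
over that region by $C\mathscr N$. Hence $\mu^2\|w\|^2\le C\mathscr N$.

Finally, $\|Pw\|\le\|Pv\|+C\|\nabla\ph\|$. So $\tn X^2\le C\mathscr N$, and the
last term of \eqref{almost} is absorbed when $\mu$ is small.
\end{proof}

By (i), the nonzero frequencies of $l_0\otimes l_0$ are longer than $2\mu$.
Thus $\Pi\,l_0\otimes l_0\,\Pi=G\Pi$. If $\|U-U_0\|_{\sigma,s}$ is small, a
Neumann series shows that the maps
\begin{equation}\label{gram}
f\mapsto\Pi\big(l\,(l_0\cdot f)\big),\qquad
f\mapsto\Pi\big(l_0\,(l\cdot f)\big)
\end{equation}
have uniformly bounded inverses on the range of $\Pi$. This holds in $L^2$ in
both settings, and in the norm $|\cdot|_\sigma$ on the torus.

\subsubsection{Estimates for one step}

\begin{lemma}\label{lem:step}
There are $\rho,\sigma_0,\mu_0,A,C>0$ such that the following holds when
$\mu\le\mu_0$, $\sigma\le\sigma_0$ and $\|U-U_0\|_{\sigma,s}\le\rho\mu$.
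\begin{itemize}
\item[(a)] In both settings, $c\tn X^2\le\B_U(X,X)\le C\tn X^2$.
\item[(b)] Equation \eqref{system} has a unique solution. For $0<\delta<\sigma$,
\[
\|v\|_{\sigma-\delta,s}\le C\delta^{-A}\mu^{-2}\|E\|_\sigma .
\]
\item[(c)] If the right side in {\rm(b)} is at most $1$, then
\[
\|\E(U+v)\|_{\sigma-\delta}\le C\delta^{-A}\mu^{-2}\|E\|_\sigma^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The form $\B_U$ is a finite sum of terms $\ip{Y',fY}$. Here $Y$ is one of
$\nabla^\gamma\ph$ (with $\gamma\ne0$), $Pw$, $\mu w$, and $Y'$ is formed from
$X'$ in the same way. The factor $f$ is a function, except in one term, where
it is the fixed operator $l_0\cdot G^{-1}\Pi\,l_0$.

Each function $f$ is within $C\rho$, in the norm $\|\cdot\|_\sigma$, of the
corresponding coefficient of $\B_{U_0}$. The largest differences are
$\mu^{-1}P_\gamma m$, which come from $\ip{w',[P,\ph]m}$ and its transpose. So
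(a) follows from Lemma~\ref{lem:coercive} when $\rho$ is small.

Let $\sigma'=\sigma-\delta/2$. The coefficients of $\B_{U_0}$ are trigonometric
polynomials independent of $\mu$, and $T_{\sigma'}$ commutes with Fourier
multipliers. By \eqref{conj},
\[
\big|\B_U(T_{\sigma'}X',T_{\sigma'}^{-1}X)-\B_{U_0}(X',X)\big|
\le C(\rho+\sigma_0)\tn{X'}\,\tn X .
\]
So the conjugated form is coercive if $\rho$ and $\sigma_0$ are small. Since
$\psi$ has mean zero, (H1) gives
\[
|\ip{l\cdot T_{\sigma'}\psi+T_{\sigma'}w',E}|
\le C\mu^{-1}\|E\|_{\sigma',\tau}\tn{X'} .
\]
The Lax--Milgram theorem now yields a solution of \eqref{system} with
$\tn{T_{\sigma'}X}\le C\mu^{-1}\|E\|_{\sigma',\tau}$. It is unique in
$\mathscr H$ by (a). In particular,
\begin{equation}\label{Xbound}
|w|_{\sigma'}+|\nabla\ph|_{\sigma'}\le C\mu^{-2}\|E\|_{\sigma',\tau}.
\end{equation}
By (H1) and \eqref{cauchy}, the norms $\|\ph\|_{\sigma-\delta,s}$ and
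$\|w\|_{\sigma-\delta,s}$ are at most $C\mu^{-2}\|E\|_\sigma$ times a fixed
negative power of $\delta$. Also $\|l\|_{\sigma-\delta,s}\le C\delta^{-1}$.
This proves (b).

By \eqref{Lv} and Lemma~\ref{lem:vanishing} below,
\[
\E(U+v)=-\mu^2l_0\cdot z+\ph\cdot\partial E+\mu^2\big((3U-1)v^2+v^3\big),
\]
and $\mu^2|z|_{\sigma'}\le C|\RR|_{\sigma'}$. By \eqref{cohom} and
\eqref{Xbound},
\[
|\RR|_{\sigma'}\le C\|E\|_{\sigma',\tau+1}\big(|w|_{\sigma'}+|\nabla\ph|_{\sigma'}\big)
\le C\mu^{-2}\|E\|_{\sigma',\tau+1}^2 .
\]
So each of the three terms of $\E(U+v)$ is bounded by
$C\mu^{-2}\|E\|_\sigma^2$ times a fixed negative power of $\delta$. Enlarging
$A$ gives (c).
\end{proof}

\subsection{Convergence of the procedure}\label{sec:conv}

Put $\sigma^{(j)}=\sigma(\frac12+2^{-j-1})$ and $\delta_j=\sigma2^{-j-2}$. Let
$U^{(0)}=U$, and let $U^{(j+1)}$ be obtained from $U^{(j)}$ by
Algorithm~\ref{alg}. With $C$ and $A$ as in Lemma~\ref{lem:step}, set
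\[
t_j=C\delta_j^{-A}\mu^{-2}\|\E(U^{(j)})\|_{\sigma^{(j)}} .
\]
As long as Lemma~\ref{lem:step} applies and $t_j\le1$,
\[
\|U^{(j+1)}-U^{(j)}\|_{\sigma^{(j+1)},s}\le t_j,\qquad t_{j+1}\le2^At_j^2 .
\]
The smallness assumption of Theorem~\ref{thm:KAM}, with a large enough
constant, gives $t_0\le\min(2^{-A-1},\rho\mu/4)$. By induction,
$t_j\le2^{-j}t_0$ and
\[
\|U^{(j)}-U_0\|_{\sigma^{(j)},s}\le\tfrac12\rho\mu+2t_0\le\rho\mu .
\]
So the step can always be repeated. The iterates converge in
$\|\cdot\|_{\sigma/2,s}$ to a solution $U^*$ with
$\|U^*-U\|_{\sigma/2,s}\le2t_0$. Symmetries are preserved by
Remark~\ref{rem:sym}.

For the last assertion of the theorem, note that by (H2) there is a
trigonometric polynomial $U_1$, with no frequency in $S$, such that
$P^2U_1=-W'(U_0)$. It is invariant under all symmetries, and
\[
\E(U_0+\mu^2U_1)=\mu^2\big(W'(U_0+\mu^2U_1)-W'(U_0)\big)=O(\mu^4)
\]
in $\|\cdot\|_{\sigma_0}$. For small $\mu$ we may therefore start from
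$U=U_0+\mu^2U_1$, with $\sigma=\sigma_0$. \qed

\section{Vanishing lemma}

We now show that the extra term does no harm. The proof uses parts (a) and (b)
of Lemma~\ref{lem:step}, but not part (c).

\begin{lemma}\label{lem:vanishing}
For every smooth $U$, the function $l\,\E(U)$ has mean zero. Under the
assumptions of Lemma~\ref{lem:step}, the solution of \eqref{system} satisfies
\[
Lw+[P^2,\ph]l+E=-\mu^2l_0\cdot z,\qquad
\mu^2|z|_{\sigma'}\le C|\RR|_{\sigma'}\quad(0<\sigma'<\sigma).
\]
\end{lemma}

\begin{proof}
The mean of $l_\alpha\E(U)$ equals the mean of
$\partial_\alpha\big(\frac12(PU)^2+\mu^2W(U)\big)$, which is zero.

The form $\B_U$ contains $\psi$ only through its derivatives. So both sides of
\eqref{system} vanish when $\psi$ is constant and $w'=0$. Hence \eqref{system}
holds for all $\psi=\Pi\psi$, whatever their mean.

Let $f=Lw+[P^2,\ph]l+E$. By \eqref{identity}, equation \eqref{system} says that
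\[
\ip{l\cdot\psi+w',f}+\mu^2\ip{w',l_0\cdot z}=\ip{\psi,\RR}.
\]
Taking $\psi=0$ gives $f=-\mu^2l_0\cdot z$. Taking $w'=0$ gives
$\Pi(lf)=\Pi\RR$. Therefore $\mu^2\Pi(l\,(l_0\cdot z))=-\Pi\RR$, and we invert
the first map in \eqref{gram}.
\end{proof}

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

We work on $\R^d$ and write $u=u_\theta$. Constants may now depend on $\mu$.

\subsection{Linear stability}

Let $v\in H^D(\R^d)$. Inverting the second map in \eqref{gram}, we can write
uniquely
\[
v=l\cdot\ph+w,\qquad \Pi\ph=\ph,\qquad \Pi(l_0w)=0 ,
\]
with $\|\ph\|+\|w\|\le C\|v\|$. Put $X=(\ph,w)$. Since $E=0$, we have $\RR=0$.
Also $z=0$. Formulas \eqref{Lv} and \eqref{identity} give
$\ip{v,L_\theta v}=\B_U(X,X)$. By Lemma~\ref{lem:step}(a),
\begin{equation}\label{linear}
c\tn X^2\le\ip{v,L_\theta v}\le C\tn X^2 .
\end{equation}
This proves (a). Note that $\|w\|_{H^D}\le C\tn X$ by ellipticity, and that
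$\tn X=0$ only if $v=0$.

\subsection{The nonlinear terms}

The norm $\tn X$ does not control $\|v\|$. Nevertheless it controls the
nonlinear terms.

\begin{lemma}\label{lem:nonlinear}
If $\|v\|\le1$, then
\[
\Big|\int(3u-1)v^3\Big|+\int v^4\le C\|v\|\,\tn X^2 .
\]
\end{lemma}

\begin{proof}
Sobolev's inequality gives $\|f\|_{L^4}\le C\||\nabla|^{d/4}f\|$. Recall that
$d\in\{2,3\}$ and $\Pi\ph=\ph$. We get
\[
\|\ph\|_{L^4}^2\le C\|\ph\|\,\|\nabla\ph\|,\qquad
\|w\|_{L^4}^2\le C\|w\|\,\|w\|_{H^2}.
\]
(For $d=2$ the first bound is Ladyzhenskaya's inequality.) Hence
\begin{equation}\label{L4}
\|\ph\|_{L^4}^2+\|w\|_{L^4}^2\le C\|v\|\,\tn X .
\end{equation}
This bounds $\int v^4$.

Now expand $v^3=(l\cdot\ph+w)^3$. By \eqref{L4}, the terms that contain $w$
contribute at most
\[
C\|w\|\big(\|\ph\|_{L^4}^2+\|w\|_{L^4}^2\big)\le C\|v\|\,\tn X^2 .
\]
The remaining term is cubic in $\ph$, with coefficient
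$(3U-1)\,l\otimes l\otimes l$. Since $U$ is even, this coefficient is odd, so
it has mean zero on $\T^N$. By \eqref{cohom} it is the divergence of a bounded
field. Integrating by parts, we bound the term by
\[
C\int|\ph|^2|\nabla\ph|\le C\|\ph\|_{L^4}^2\|\nabla\ph\|\le C\|v\|\,\tn X^2 .
\qedhere
\]
\end{proof}

By \eqref{linear} and Lemma~\ref{lem:nonlinear}, there is $\delta_*>0$ such
that $\|v\|\le2\delta_*$ implies
\begin{equation}\label{energy}
c\tn X^2\le\F(v)\le C\tn X^2,\qquad \ip{\F'(v),v}\ge c\tn X^2 .
\end{equation}
Here $\F'(v)=L_\theta v+\mu^2((3u-1)v^2+v^3)$. This proves (b).

\subsection{Decay of perturbations}

The perturbation satisfies $\partial_tv=-\F'(v)$. The operator $P^2$ is
self-adjoint and nonnegative, and the other terms are Lipschitz on bounded
subsets of the algebra $H^D$. By the standard theory of semilinear parabolic
equations \cite{Hen}, there is a unique local solution in $H^D$. It is smooth
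for $t>0$, and it continues as long as its $H^D$ norm stays bounded.

While $\|v\|\le2\delta_*$, \eqref{energy} gives
\[
\frac d{dt}\|v\|^2\le-c\,\F(v)\le0,\qquad
\frac d{dt}\F(v)=-\|\partial_tv\|^2\le0 .
\]
So $\|v(t)\|\le\|v_0\|$ throughout. Also
$\|v\|_{H^D}\le C(\|v\|+\tn X)$ stays bounded, so the solution is global.
Since $\F(v(t))$ is nonincreasing,
\[
t\,\F(v(t))\le\int_0^t\F(v(t'))\,dt'\le C\|v_0\|^2 .
\]
Hence $\tn{X(t)}\le Ct^{-1/2}\|v_0\|$, and $\|w\|_{L^\infty}$ obeys the same
bound.

For $\ph$, split the integral of $|\hat\ph|$ over $|p|\le\mu$ at the radius
$t^{-1/2}$. For $t\ge1$, the Cauchy--Schwarz inequality gives
\[
\|\ph\|_{L^\infty}\le Ct^{-1/2}\|\ph\|+C(\log(2+t))^{1/2}\|\nabla\ph\| .
\]
This proves (c). \qed

\section{Consequences for the Lifshitz--Petrich model}

To prove Theorem~\ref{thm:LP} we verify (H1)--(H4) for
$U_0=a\sum_{k\in S}e_k$, with $a=a(\lambda)$. Now $\CC$ is the union of the
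circles of radii $1$ and $q$, which we call inner and outer.

We use that $\Z[\zeta]$ is the ring of integers of $\mathbb Q(\zeta)$. Its real
subring is $\Z[q^2]$, and $q^2$ is a unit whose conjugate is $q^{-2}$. Each
prime dividing $Q$ has a single prime ideal above it.

\subsection{The wave vectors}

Let $k\mapsto k^*$ be a Galois automorphism that sends $q^2$ to $q^{-2}$. For
$k\in\Lambda\setminus\{0\}$, the product $|k|^2|k^*|^2$ is a positive integer,
and $|k^*|\le|n(k)|$. So (H1) holds with $\tau=1$.

Write $|k|^2=x+yq^2$ with $x,y\in\Z$, and put
\[
\nu(k)=x+y=\frac{|k|^2+q^2|k^*|^2}{1+q^2}.
\]
This is a positive definite quadratic form on $\Lambda$ with integer values.
Hence the vectors with $\nu=1$ form a simply laced root system. It has rank
four, it contains $S$, and its cardinality is a multiple of $Q$.

The only simply laced systems of rank four with at least twenty roots are
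$A_4$, with $20$, and $D_4$, with $24$. So $S$ is the whole system. It is of
type $D_4$ for $Q=12$ and of type $A_4$ for $Q=10$. (These lattices are
familiar from the theory of tilings \cite{BJS,BKSZ}.) Since $\nu=1$ on
$\Lambda\cap\CC$, we get $\Lambda\cap\CC=S$.

For $k\in S$, let $N_j$ be the number of $k'\in S$ with $\nu(k-k')=j$. For
$\kappa\in S-S$ with $\nu(\kappa)=j$, let $r_j$ be the number of ways to write
$\kappa=k-k'$ with $k,k'\in S$. In the usual coordinates for $D_4$ and $A_4$
one reads off
\[
\begin{array}{c|c|c|c}
Q&(N_0,\dots,N_4)&(r_0,\dots,r_4)&\sum N_jr_j\\ \hline
12&(1,8,6,8,1)&(24,8,6,2,1)&141\\
10&(1,6,6,6,1)&(20,6,4,2,1)&93
\end{array}
\]
The coefficient of $W'(U_0)$ at any $k\in S$ is
$-\lambda a-r_1a^2+a^3\sum N_jr_j$. Thus (H2) reads
\[
\lambda=141a^2-8a\quad(Q=12),\qquad\lambda=93a^2-6a\quad(Q=10).
\]
It is solved by $a(\lambda)$. The condition $\lambda\in I_Q$ becomes
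\begin{equation}\label{range}
\tfrac4{141}<a<\tfrac4{51}\quad(Q=12),\qquad
\tfrac1{31}<a<\tfrac2{27}\quad(Q=10).
\end{equation}

\subsection{The modes of the pattern}

The function $V=-\lambda-2U_0+3U_0^2$ has its frequencies in $S-S$. There
$\hat V(\kappa)=a\,h_{\nu(\kappa)}$, where
\[
(h_0,\dots,h_4)=
\begin{cases}
(8-69a,\ 24a-2,\ 18a,\ 6a,\ 3a),&Q=12,\\
(6-33a,\ 18a-2,\ 12a,\ 6a,\ 3a),&Q=10 .
\end{cases}
\]
So $H=a\sum h_jE_j$, where $E_j$ is the $0$--$1$ matrix of the relation
$\nu(k-k')=j$ on $S$. We treat odd and even functions on $S$ separately.

On odd functions, $E_4=-1$, $E_2=0$ and $E_3=-E_1$. The Gram matrix of the
roots is $2+E_1-E_3-2E_4$, which equals $4+2E_1$ there. The root system is
irreducible, so this matrix is $Q$ times the orthogonal projection on the
four-dimensional space of linear functions. Hence $E_1=Q/2-2$ on linear
functions, and $E_1=-2$ on the odd functions orthogonal to them.

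Even functions are functions on the $Q$ lines through the roots. On them
$E_4=1$, and $E_1=E_3$ is the adjacency matrix of the graph that joins
non-orthogonal lines. On even functions of mean zero, $E_2=-2(1+E_1)$. For
$D_4$ the graph is $K_{4,4,4}$, with nontrivial eigenvalues $0$ and $-4$. For
$A_4$ it is the line graph of $K_5$, with nontrivial eigenvalues $1$ and $-2$.

The eigenvalues of $H/a$ are therefore
\begin{equation}\label{eigen}
\begin{array}{c|c|c|c|c}
Q&\text{linear}&\text{other odd}&\text{constant}&\text{other even}\\ \hline
12&0&12-108a&282a-8&8-102a,\ \ 16-78a\\
10&0&10-60a&186a-6&4-54a,\ \ 10-54a
\end{array}
\end{equation}
Under \eqref{range}, all of them except the first are positive. This is the
first part of (H3).

For the second part, note that $\nabla P(k)$ is a nonzero multiple of $k$. Given
$p\ne0$, at most one pair $\pm\zeta^j$ is orthogonal to $p$. The other powers
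of $\zeta$ include four consecutive ones, and these form a basis of $\Lambda$.
So the sum in (H3) is positive.

\subsection{The other critical modes}

Fix $p\in\CC\setminus S$. Then $p\notin\Lambda$. Let
\[
\KK=\{\kappa\in S-S:\ \kappa\ne0,\ p+\kappa\in\CC\}.
\]
Condition (H4) is $\sum_{\kappa\in\KK}|h_{\nu(\kappa)}|<h_0$.

By the law of cosines, the squared distances between distinct points of $S$ are
\[
\begin{array}{c|c|c}
Q&\text{both inner}&\text{one inner, one outer}\\ \hline
12&q^{-2},\ 1,\ 2,\ 3,\ q^2,\ 4&1,\ 2,\ q^2,\ 2+q^2,\ 2q^2,\ 1+2q^2\\
10&q^{-2},\ \sqrt5/q,\ q^2,\ \sqrt5\,q,\ 4&q^{-2},\ 1,\ q^2,\ 2+q^2,\ 1+2q^2,\ q^4
\end{array}
\]
For two outer points, multiply the entries under ``both inner'' by $q^2$. Apart
from $2+q^2$ and $1+2q^2$, all these numbers are divisible only by primes above
$Q$.

\emph{Case 1: $\KK$ contains two vectors that are not parallel.} Every
$\kappa\in\KK$ satisfies
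\begin{equation}\label{trace}
p\bar\kappa+\bar p\kappa=|p+\kappa|^2-|p|^2-|\kappa|^2\in\Z[\zeta].
\end{equation}
Two independent equations of this kind can be solved for $p$ and $\bar p$. So
$p\in\mathbb Q(\zeta)$. Since $p\notin\Z[\zeta]$, it has negative valuation at
some prime ideal $\mathfrak p$.

The product $p\bar p$ is a unit, so $\bar p$ has positive valuation at
$\mathfrak p$. In particular $\mathfrak p\ne\bar{\mathfrak p}$, and so
$\mathfrak p$ does not divide $Q$. By \eqref{trace}, every $\kappa\in\KK$ has
$\bar\kappa\in\mathfrak p$, and hence $|\kappa|^2\in\mathfrak p$.

Thus $|\kappa|^2$ is $2+q^2$ or $1+2q^2$. These two numbers cannot both lie in
$\mathfrak p$, because their difference $q^2-1$ divides $2$. So all vectors of
$\KK$ have the same length, and $\nu=3$ on $\KK$.

A circle centered at $p$ meets $\CC$ in at most four points. The sum is
therefore at most $4h_3=24a$. By \eqref{range} this is less than $h_0$, for
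both values of $Q$.

\emph{Case 2: all vectors of $\KK$ are parallel.} A line meets $\CC$ in at most
four points, one of which is $p$. So $\KK$ has at most three elements.

For $Q=10$, the sum is at most $3\max(2-18a,\,12a)$. This is less than $6-33a$
for $0<a<2/23$, which covers \eqref{range}.

For $Q=12$ we need more. For $\kappa\ne0$, the set $\CC\cap(\CC-\kappa)$ has at
most eight points, two for each pair of circles. Exactly $r_{\nu(\kappa)}$ of
them lie in $S$. If $\kappa\in\KK$, then $p$ is one more such point.
\begin{itemize}
\item Since $r_1=8$, we cannot have $\nu(\kappa)=1$.
\item If $|\kappa|^2=2q^2>4$, the two inner circles are disjoint. Only six
points remain, and $r_2=6$. So this value is impossible too.
\item The other value with $\nu=2$ is $|\kappa|^2=2$. It is not a squared
distance between outer points of $S$. So the six points of $S$ exhaust the
other three pairs of circles, and both $p$ and $p+\kappa$ are on the outer
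circle.
\end{itemize}
A line meets the outer circle at most twice. Hence at most one element of $\KK$
has $\nu=2$, and the others have $\nu\ge3$. The sum is at most
$18a+6a+6a=30a$. This is less than $8-69a$ for $a<8/99$, which covers
\eqref{range}.

This proves (H4).

\begin{proof}[Proof of Theorem~\ref{thm:LP}]
Hypotheses (H1)--(H4) hold for every $\lambda$ in the compact set $J$.
Theorem~\ref{thm:KAM} gives $U$. It is invariant under multiplication by
$\zeta$, so it is even and $u_0$ has the stated rotational symmetry.
Theorem~\ref{thm:stab} applies to it.

For small $\mu$, the coefficients $\hat U(k)$ with $k\in S$ are nonzero. A
period $x$ of $u_0$ would then satisfy $k\cdot x\in2\pi\Z$ for all
$k\in\Lambda$. Since $\Lambda$ is dense, $x=0$.
\end{proof}

\subsection{Sharpness of the range}\label{sec:sharp}

To the left of $\overline{I_Q}$, the amplitude equation has no real root
$a\neq0$. To the right, the pattern is unstable.

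\begin{proposition}
Let $\lambda>\sup I_Q$ and $\mu>0$. Let $u$ be a steady state that is
sufficiently close to $U_0(\theta+\Omega x)$ in $L^\infty$, where the required
closeness does not depend on $\mu$. Then $P^2+\mu^2W''(u)$ has negative
spectrum.
\end{proposition}

\begin{proof}
By \eqref{eigen}, $H$ has a real even eigenvector $(y_k)$ with eigenvalue
$h<0$. Let $v=f\sum_ky_ke_k$, where $f\in L^2(\R^2)$ is real, nonzero, and has
its frequencies in $|p|\le\eta_1$. For small $\eta_1$ we have
$\ip{v,Vv}=h\|v\|^2$ and $\|Pv\|\le C\eta_1\|v\|$. If $W''(u)$ is within
$|h|/2$ of $V$, then
\[
\ip{v,(P^2+\mu^2W''(u))v}\le\big(C\eta_1^2+\mu^2h/2\big)\|v\|^2 .
\]
The right side is negative when $\eta_1$ is small.
\end{proof}

\begin{remark}
We have proved that the quasicrystals are local minimizers and attract nearby
solutions. We have not proved that they minimize the energy among all patterns,
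as the computations of \cite{LP,JTZS} suggest for part of $I_Q$.
Theorems~\ref{thm:KAM} and~\ref{thm:stab} also hold for $d=3$, but we have not
checked their hypotheses for icosahedral patterns such as those of \cite{SAKR}.
\end{remark}

\end{document}
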